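\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathsf e}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{\textbf{Tracy--Widom and Gaussian fluctuations of the extreme eigenvalues of random simplicial complexes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be the adjacency matrix of the Linial--Meshulam complex $X(d,n,p)$. We determine the limiting distribution of the extreme eigenvalues of $A-\E[A]$, and of the extreme nontrivial eigenvalues of $A$, for all $d\ge2$ and $np(1-p)\ge(\log n)^{C}$. At each edge of the spectrum they form an Airy$_1$ point process translated by an independent Gaussian variable, whose variance we compute. For fixed $p$, the extreme eigenvalue follows the Tracy--Widom law if $d=2$, a convolution of the Tracy--Widom and Gaussian laws if $d=3$, and a Gaussian law if $d\ge4$. The gaps between extreme eigenvalues are those of the GOE in every dimension. This answers a question of Leibzirer and Rosenthal. The proof rests on a self-consistent equation for the resolvent that is accurate to all orders in $1/n$ and in the sparsity.
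\end{abstract}

\section{Introduction}

The fluctuations at the spectral edge of the Erd\H{o}s--R\'enyi graph $G(n,p)$ are well understood when $np\ge n^{\varepsilon}$. The largest nontrivial eigenvalue has Tracy--Widom fluctuations when $np$ is much larger than $n^{1/3}$ \cite{EKYY12,LS18}, and Gaussian fluctuations when it is much smaller \cite{HLY20,HK21}. In the second case the Tracy--Widom law reappears once a random shift is subtracted \cite{HLY20,Lee24,HY22}.

The analogue of $G(n,p)$ in dimension $d$ is the complex $X(d,n,p)$ of Linial, Meshulam and Wallach \cite{LM06,MW09}. Its adjacency matrix $A$ has order $N=\binom nd$. Gundert and Wagner \cite{GW16} found the order of magnitude of its eigenvalues. Knowles and Rosenthal \cite{KR17} proved the semicircle law, and showed that $\|A-\E[A]\|=(2+o(1))\sqrt{dnp(1-p)}$ if $np(1-p)/\log^4n\to\infty$. Leibzirer and Rosenthal \cite{LR22} reduced $\log^4n$ to $\log n$, and asked for the limiting distribution of this norm. Other work concerns global statistics of the spectrum \cite{KT25,AKS26,Don26}. To our knowledge, even the order of the fluctuations at the edge was unknown for every $d\ge2$ and every $p$ in this range.

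In this paper we find the joint limit law at the two edges for all $d\ge2$, down to polylogarithmic degrees (Theorem \ref{thm:main}). Existing universality theorems do not cover this model, for two reasons. Its entries are dependent, in contrast with the band and inhomogeneous matrices of \cite{Sod10,LZ26}. Moreover, only $O(N^{1/d})$ entries in a row can be nonzero, and the graph of these positions has many short cycles. The cycles displace the edge both deterministically and randomly, and for large $d$ the displacement exceeds the eigenvalue spacing by a large power of $n$.

The proof has three steps. Section \ref{sec:local} proves a local law, with separate bounds for real and imaginary parts. It uses an equation for products of two resolvent entries, in the spirit of \cite{EKYY13}. Section \ref{sec:sce} constructs a polynomial equation for the Stieltjes transform by a cumulant expansion. This idea goes back to \cite{KKP96,HKR18,LS18,HLY20}. We carry it out as a contraction in a weighted $\ell^1$ norm, so that no diagrams need to be enumerated. We also avoid the hierarchy of random corrections of \cite{Lee24,HY22}, by showing only that the error in the equation is almost constant near the edge. Section \ref{sec:edge} proves that this constant is Gaussian, and verifies microscopic loop equations around the randomly shifted edge. Such equations were used for regular graphs in \cite{HMY24}, and Bourgade and Huang \cite{BH26} proved that they characterize the Airy process.

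\section{Preliminaries and results}

Fix $d\ge2$. A $j$-cell is a subset of $[n]$ of size $j+1$. The complex $X(d,n,p)$ contains all cells of dimension less than $d$. It contains the $d$-cell $\tau$ when $\chi_\tau=1$, where the $\chi_\tau$ are independent Bernoulli$(p)$ variables. Fix an orientation of every cell. Let $\partial\tau\in\{0,\pm1\}^{N}$ be the boundary of $\tau$, and let $I_\tau$ be the coordinate projection on its $d+1$ faces. The adjacency matrix of \cite{KR17,LR22} is
\[
A=\sum_\tau\chi_\tau B_\tau,\qquad B_\tau=I_\tau-(\partial\tau)(\partial\tau)^{T}.
\]
Thus $(B_\tau)_{ab}=\pm1$ if $a\cup b=\tau$, and $(B_\tau)_{ab}=0$ otherwise. We write
\[
N=\binom nd,\qquad D=d(n-d),\qquad \beta=d(d+1),\qquad q=\sqrt{Dp(1-p)}.
\]
(In \cite{KR17,LR22} the letter $q$ has a different meaning.)

The results below apply to each of the two matrices $A-\E[A]$ and $A+pdI$. For the second matrix we discard the $\binom{n-1}{d-1}$ largest eigenvalues, which are the trivial ones, of order $np$. List the remaining eigenvalues from the top as $\lambda_1^+\ge\lambda_2^+\ge\cdots$, and from the bottom as $-\lambda_1^-\le-\lambda_2^-\le\cdots$. The Airy$_1$ process $\mathfrak a_1>\mathfrak a_2>\cdots$ is the limit of the points $N^{2/3}(\lambda_i-2)$ for an $N\times N$ GOE matrix with limiting spectrum $[-2,2]$. Its top point has the Tracy--Widom law.

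\begin{thm}\label{thm:main}
For every $d\ge2$ there is a constant $C_0$ with the following property. Suppose that $np(1-p)\ge(\log n)^{C_0}$ and $p\to p_\infty\in[0,1]$. Then there are deterministic numbers
\begin{equation}\label{eq:L}
L_n^\pm=2q\mp(d-1)(1-2p)+o(1)
\end{equation}
and random variables $\cG_n^\pm,\mathfrak a^\pm_{n,i}$ such that
\[
\lambda_i^\pm=L_n^\pm+N^{-1/2}\cG_n^\pm+qN^{-2/3}\mathfrak a_{n,i}^\pm ,
\]
and $(\cG_n^+,\cG_n^-)$, $(\mathfrak a_{n,i}^+)_i$, $(\mathfrak a_{n,i}^-)_i$ converge jointly, in finite-dimensional distributions, to three independent limits. The limits $(\mathfrak a_i^\pm)_i$ are Airy$_1$ processes. The limit $(\cG^+,\cG^-)$ is a centered Gaussian vector with
\begin{align*}
\operatorname{Var}(\cG^\pm)&=d(d+1)(1-2p_\infty)^2+p_\infty(1-p_\infty)\frac{6d-4}{(d-1)^2},\\
\operatorname{Cov}(\cG^+,\cG^-)&=d(d+1)(1-2p_\infty)^2-p_\infty(1-p_\infty)\frac{6d+4}{(d+1)^2}.
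\end{align*}
\end{thm}

The variance is positive for every $p_\infty$. Comparing the two scales gives the law of the extreme eigenvalue.

\begin{cor}[Transition]\label{cor:transition}
Under the assumptions of Theorem \ref{thm:main}, the gaps $q^{-1}N^{2/3}(\lambda^\pm_i-\lambda^\pm_{i+1})$ converge to those of the Airy$_1$ process. Suppose also that $qN^{-1/6}\to\vartheta\in[0,\infty]$. Then
\[
q^{-1}N^{2/3}(\lambda_1^\pm-L_n^\pm)\Rightarrow\mathfrak a_1^\pm\quad\text{if }\vartheta=\infty,\qquad
N^{1/2}(\lambda_1^\pm-L_n^\pm)\Rightarrow\cG^\pm+\vartheta\mathfrak a_1^\pm\quad\text{if }\vartheta<\infty .
\]
For fixed $p\in(0,1)$ we have $\vartheta=\infty$ if $d=2$, $\vartheta^2=3\cdot6^{1/3}p(1-p)$ if $d=3$, and $\vartheta=0$ if $d\ge4$. For $d=2$ the transition occurs at $p(1-p)\asymp n^{-1/3}$.
\end{cor}

\begin{cor}[Law of the norm]\label{cor:norm}
Consider $A-\E[A]$ under the assumptions of Corollary \ref{cor:transition}. With probability tending to one, $\|A-\E[A]\|$ equals $\lambda_1^-$ if $p_\infty<1/2$, and equals $\lambda_1^+$ if $p_\infty>1/2$. If $p=1/2$, then $L_n^+=L_n^-$, and the norm, centered and scaled as above, converges to the maximum of the two limits in Corollary \ref{cor:transition}.
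\end{cor}

\begin{rem}
The two terms of the variance can be interpreted as follows. The first is the contribution of the number of $d$-cells, as for graphs. The second has no counterpart for graphs. Its coefficient equals $2\sum_{k\ge3}kd^{2-k}$, and the $k$-th summand corresponds to the $k$-cycles in the links of $(d-2)$-cells.
\end{rem}

We use two results from the literature. The first is \cite[Theorem 5.1]{KR17}, which gives, for $np(1-p)\ge2$ and $0<\varepsilon\le1$,
\begin{equation}\label{eq:KR}
\PP\Big(\|A-\E[A]\|>(2\sqrt d+\varepsilon)\sqrt{np(1-p)}\Big)\le Cn^d\exp\big(-c\varepsilon^{3/2}(np(1-p))^{1/4}\big).
\end{equation}
The second is a special case of the edge convergence criterion in \cite[Section 1.1]{BH26}. For a function $s$ on $\mathbb C\setminus\mathbb R$, put
\[
\mathcal Q_s(w;w_1,\dots,w_k)=\big(s(w)^2+s'(w)-w\big)\prod_{j}s(w_j)+2\sum_j\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\prod_{l\ne j}s(w_l).
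\]

\begin{thm}[Bourgade--Huang]\label{thm:BH}
Let $s_n(w)=b_n+\sum_i(x_{n,i}-w)^{-1}$, where $b_n$ and the finitely many points $x_{n,i}$ are real and random, and $s_n(w)$ has finite moments of all orders. Suppose that for each $k\ge0$, uniformly on compact subsets of $\mathbb C\setminus\mathbb R$,
\[
\E\,\mathcal Q_{s_n}(w_0;w_1,\dots,w_k)=o(1)\Big(1+\E\max_{0\le j\le k}|s_n(w_j)|^{k+2}\Big).
\]
Then $\sum_i\delta_{x_{n,i}}$ converges in law to the Airy$_1$ process, for the vague topology.
\end{thm}

\paragraph{Conventions.}
Matrix indices $a,b,c,x,y$ are $(d-1)$-cells, $\tau$ is a $d$-cell, and $\langle Y\rangle=N^{-1}\Tr Y$. Positive constants $C,c$ depend only on $d$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $\exp(-c\log^{10}N)$. We write $Z\prec Y$, or $Z=O_\prec(Y)$, if $|Z|\le(\log N)^CY$ w.h.p. We write $Z\ll Y$, or $Z=o_*(Y)$, if $Z\prec q^{-c}Y$. These bounds are uniform in all indices and, by a net argument, in the spectral parameters. Only finitely many exponents $C,c$ occur. The constant $C_0$ is chosen last, so that each factor $(\log N)^Cq^{-c}$ tends to zero.

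\section{Bounds on the resolvent}\label{sec:local}

Put $\xi_\tau=(\chi_\tau-p)/q$ and $H=\sum_\tau\xi_\tau B_\tau$. Then $|\xi_\tau|\le1/q$ and $\E\xi_\tau^2=1/D$. There are $ND/\beta$ cells $\tau$, and $q^2\le Cn\le CN^{1/2}$. Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\textstyle\sum_\tau\xi_\tau\prec N^{1/2},\qquad\langle H^2\rangle-1\prec N^{-1/2}.
\end{equation}
Let $\Pi$ be the orthogonal projection on the coboundaries, which has rank $\binom{n-1}{d-1}$. The upper Laplacian of the complete complex is $n(I-\Pi)$. The nonzero eigenvalues of $B_\tau$ are $1$, with multiplicity $d$, and $-d$. Hence
\[
\textstyle\sum_\tau B_\tau=n\Pi-dI,\quad B_\tau^2=dI_\tau-(d-1)B_\tau,\quad\Tr B_\tau^2=\beta,\quad\Tr B_\tau^3=-(d-1)\beta .
\]
In particular $|\Pi_{ab}|\le d/n$ and $\sum_b|\Pi_{ab}|\le C$. We study the upper edge of
\[
H+\omega\Pi,\qquad\text{where }\omega=0\text{ or }7\le|\omega|\le n/q .
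\]
Up to the factor $q$, the two matrices of Theorem \ref{thm:main} correspond to $\omega=0$ and $\omega=np/q$. Changing the sign of the matrix replaces $(p,\omega)$ by $(1-p,-\omega)$, so the lower edge is covered as well.

For $z=E+\ii\eta$ set $G=(H+\omega\Pi-z)^{-1}$, $m=\langle G\rangle$ and $R=G-mI$. Define
\[
\cS[Y]=\frac1D\sum_\tau B_\tau YB_\tau,\qquad\Sigma=\cS[I]=\alpha(I-\Pi)+\frac1d\Pi,\qquad\alpha=\frac{n-1}{n-d},
\]
and let $\cS_0[Y]$ be the diagonal part of $\cS[Y]$. Note that $\Sigma_{aa}=1$. Let
\[
M=(\omega\Pi-z-m\Sigma)^{-1}=\mu I+\nu\Pi,\qquad\mu=-\frac1{z+\alpha m},\qquad\nu=\frac1{\omega-z-m/d}-\mu .
\]
Sums over $\tau$ that involve $MB_\tau$ are controlled by $\pi_{a\tau}=\sum_{c\subset\tau}(\delta_{ac}+|\Pi_{ac}|)$. We have
\begin{equation}\label{eq:pi}
\frac1D\sum_\tau\pi_{a\tau}\le C,\qquad\frac1D\sum_{\tau\supset x}\pi_{a\tau}\le\frac Cn\quad(x\ne a).
\end{equation}
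For the part of $\pi_{a\tau}$ that comes from $\Pi$, the second bound also holds when $x=a$.

Call $a,b$ adjacent if $|a\cup b|=d+1$. Let $S$ be the transition matrix of the simple random walk on the resulting $D$-regular graph, and let $J_{ab}=1/N$. Since $(S^d)_{ab}\ge c/N$ for disjoint $a,b$, any two rows of $S^d$ have common mass at least $c$. Hence $\|S^t-J\|_{\infty\to\infty}\le Ce^{-ct}$. For $|u|\le1+c$ we may therefore define
\begin{equation}\label{eq:Theta}
\Theta_u=\sum_{t\ge0}u^t(S^t-J),\qquad\text{so that}\qquad\Theta_u(I-uS)=I-J .
\end{equation}

\subsection{A concentration inequality}

Write $\partial_\tau=\partial/\partial\xi_\tau$ and $\nabla_\tau h=q(h|_{\chi_\tau=1}-h|_{\chi_\tau=0})$. Thus $\nabla_\tau h$ does not depend on $\xi_\tau$. For smooth $h$, it is the average of $\partial_\tau h$ over the segment between the two values of $\xi_\tau$. If $\E_\tau$ denotes expectation over $\xi_\tau$ alone, then
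\begin{equation}\label{eq:ibp}
h-\E_\tau h=\xi_\tau\nabla_\tau h,\qquad\E_\tau[\xi_\tau h]=D^{-1}\nabla_\tau h .
\end{equation}
For $f=\xi_\tau g$ it follows, with suprema over that segment, that
\begin{equation}\label{eq:rem}
\xi_\tau\nabla_\tau f=\Big(\xi_\tau-\frac{\partial_\tau}D\Big)g+O\Big(\frac{\sup|\partial_\tau^2g|}{Dq}\Big),\qquad|\nabla_\tau f|\le\sup|g|+\frac{\sup|\partial_\tau g|}q .
\end{equation}
The next lemma is a variant of Chatterjee's method \cite{Cha07} that allows a random control parameter. We need this because the location of the edge is random.

\begin{lem}\label{lem:conc}
Let $k=\lceil\log^{10}N\rceil$. Let $Z,f_\tau$ and $Y>0$ be real functions of the complex, with $|Z|,|f_\tau|,Y,Y^{-1}\le\mathcal B$. Suppose that on an event $\Omega$, for all $\tau$,
\[
\Big|Z-\sum_\tau\xi_\tau\nabla_\tau f_\tau\Big|\le Y,\qquad\frac1D\sum_\tau|\nabla_\tau f_\tau|\big(|\nabla_\tau Z|+|\nabla_\tau Y|\big)\le Y^2,\qquad|\nabla_\tau Z|+k|\nabla_\tau Y|\le qY .
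\]
Then $\PP(|Z|\ge CkY)\le e^{-k}+(N\mathcal B)^C\PP(\Omega^c)$.
\end{lem}

\begin{proof}
For $C_1\ge1$ put $V=\min\{Z_+/(C_1kY),1\}$ and $\Phi=V^k/Y$. On $\Omega$, flipping $\chi_\tau$ changes $Y$ by a factor $1+O(1/k)$, and
\[
|\nabla_\tau V|\le CY^{-1}\big(k^{-1}|\nabla_\tau Z|+|\nabla_\tau Y|\big).
\]
So the flip changes $V$ by at most $C/k$. Since $(V+C/k)^{k-1}\le C'(V^{k+1}+3^{-k})$, we get
\[
|\nabla_\tau\Phi|\le Ck(V^{k+1}+3^{-k})Y^{-2}\big(|\nabla_\tau Z|+|\nabla_\tau Y|\big).
\]
By \eqref{eq:ibp}, $\E[\xi_\tau(\nabla_\tau f_\tau)\Phi]=D^{-1}\E[\nabla_\tau f_\tau\nabla_\tau\Phi]$. Therefore
\[
C_1k\,\E V^{k+1}\le\E[Z\Phi]\le Ck(\E V^{k+1}+3^{-k})+(N\mathcal B)^C\PP(\Omega^c),
\]
with $C$ independent of $C_1$. Take $C_1=2C$, use $\PP(V=1)\le\E V^{k+1}$, and repeat the argument for $-Z$.
\end{proof}

\subsection{The local law}

Let $\mathbf D=\{E+\ii\eta:\ ||E|-2|\le\frac12,\ N^{-3/4}\le\eta\le2N^2\}$, and define
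\[
\gamma=\im m+\frac1{N\eta},\qquad\Psi=\sqrt{\frac\gamma{N\eta}},\qquad(\ell_0,\theta_0)=(\re,1),\qquad(\ell_1,\theta_1)=(\im,\gamma),\qquad\Lambda_i=\frac{\theta_i}q+\Psi .
\]

\begin{prop}\label{prop:local}
Let $K=\log^{50}N$. With high probability, for all $z\in\mathbf D$, all $a,b$ and $i=0,1$,
\begin{equation}\label{eq:H}
|\ell_iR_{ab}|+|\ell_i(m-\mu)|\le K\Lambda_i .
\end{equation}
\end{prop}

The proof is a bootstrap. Until it is complete, we work on an event $\Omega$ on which $\langle H^2\rangle\le2$ and \eqref{eq:H} holds at the spectral parameters under consideration and at all points of $\mathbf D$ above them. Conclusions drawn from Lemma \ref{lem:conc} then hold outside an event of probability $N^C(e^{-k}+\PP(\Omega^c))$. We first collect some consequences of \eqref{eq:H}.

As long as $|m|\le2$ we have $\Lambda_i\le Cq^{-1/2}$, so $m+(z+m)^{-1}\prec q^{-1/2}$. The roots of the unperturbed equation are $m_{sc}$ and $1/m_{sc}$, where $m_{sc}$ is the Stieltjes transform of the semicircle law. Their distance increases with $\eta$, so continuity from $\eta=2N^2$ gives
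\begin{equation}\label{eq:msc}
m-m_{sc}\prec q^{-1/4}.
\end{equation}
By interlacing, a positive fraction of the eigenvalues is bounded. Hence $\gamma\ge c\eta/(1+\eta^2)$, and so $|\ell_im|+|\ell_i\mu|+|\ell_i\nu|\le C\theta_i$.

Call a quantity $h$ \emph{bounded}, \emph{small} or \emph{negligible} if, for both $i=0$ and $i=1$, we have $\ell_ih\prec\theta_i$, $\ell_ih\prec\Lambda_i$ or $\ell_ih\ll\Lambda_i$, respectively. Since $\Lambda_i\le2\theta_i$ and $\gamma\Lambda_0\le C\Lambda_1$, the following rules hold. Multiplication by a bounded quantity preserves each class. A product of two small quantities is negligible. Division by $q$ turns bounded into small, and small into negligible. The entries of $G$ are bounded, and those of $R$ are small.

The Ward identity gives
\begin{equation}\label{eq:ward}
\frac1N\sum_c|G_{cb}|^2=\frac{\im G_{bb}}{N\eta}\le CK\Psi^2,\qquad\text{and hence}\qquad\partial_\tau m,\ \partial_\tau^2m\prec\Psi^2,\qquad\partial_\tau\Lambda_i\prec\frac{\Lambda_i}{N\eta}.
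\end{equation}
The last bound makes the terms with $\nabla_\tau Y$ harmless whenever Lemma \ref{lem:conc} is used in this section. We also have $|G_{ab}|\le C$ and $|\ell_iG_{ab}|\le Cq\Lambda_i$. By the resolvent identity, moving one variable $\xi_\tau$ along its segment changes $\ell_iG_{ab}$ by at most $C\Lambda_i$, and changes $m$ by $O_\prec(\Psi^2)\ll\gamma$. All of the above bounds therefore persist along the segment. We use this without further comment.

Two identities drive the proof. The first is
\begin{equation}\label{eq:dR}
\partial_\tau R_{xy}=-m^2(B_\tau)_{xy}-m(B_\tau R)_{xy}-m(B_\tau R)_{yx}-(RB_\tau R)_{xy}-\delta_{xy}\partial_\tau m .
\end{equation}
This quantity is always bounded. It is small unless $x\cup y=\tau$, and negligible if neither $x$ nor $y$ is a face of $\tau$. The second follows from $-MHG=G-M+mM\Sigma G$. For any smooth $F$, the functions $g_\tau=-(MB_\tau G)_{ab}F$ satisfy
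\begin{equation}\label{eq:SD}
\sum_\tau\Big(\xi_\tau-\frac{\partial_\tau}D\Big)g_\tau=\mathcal Z_{ab}F+\frac1D\sum_\tau(MB_\tau G)_{ab}\,\partial_\tau F,
\end{equation}
where $\mathcal Z=G-M-M\cS[R]G+D^{-1}\sum_\tau(\partial_\tau M)B_\tau G$. The off-diagonal entries of $\cS[R]$ vanish for non-adjacent cells, and are $1/D$ times a small quantity for adjacent cells. Thus
\begin{equation}\label{eq:Z}
\mathcal Z_{ab}=(R-m^2\cS_0[R])_{ab}+(m-\mu)\delta_{ab}+\text{negligible}.
\end{equation}

\subsection{Averaged products of two entries}

Take a second parameter $\tilde z\in\mathbf D$, mark its quantities with a tilde, and put $u=m\tilde m$. On sums of products $h(z)\tilde h(\tilde z)$, define $\ell_{ij}$ by linearity from $\ell_{ij}(h\tilde h)=\ell_ih\cdot\ell_j\tilde h$. This is a linear combination of the four values obtained by conjugating $z$ or $\tilde z$. Define the \emph{size} $[Z]=\max_{i,j}|\ell_{ij}Z|/(\Lambda_i\tilde\Lambda_j)$, and write $Z\simeq Z'$ if $[Z-Z']\ll1$. We have $[h\tilde h]\prec1$ if both factors are small, $[h\tilde h]\prec q$ if one is small and the other bounded, and $[h\tilde h]\prec q^2$ if both are bounded. Put
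\[
T_a^{by}=\frac1D\sum_\tau(B_\tau R)_{ab}(B_\tau\tilde R)_{ay}.
\]

\begin{lem}\label{lem:T}
Let $w_{abxy}$ be deterministic real weights with $\sum|w|\le C$. Suppose that the sets $\{a=b\}$ and $\{x=y\}$ have $|w|$-mass $O(1/n)$. Suppose the same of $\{a=c\}$ and $\{x=c\}$ for every cell $c$, and of $\{b=c\}$ and $\{y=c\}$ for every $c$ outside a set $\mathcal H$ of at most two cells. Then
\[
Z:=\sum w_{abxy}\Big(R_{ab}\tilde R_{xy}-u\delta_{ax}T_a^{by}-u\delta_{ay}T_a^{bx}-u^2\E[H_{ab}H_{xy}]\Big)\simeq0 .
\]
\end{lem}

\begin{proof}
Let $g_\tau=-\sum w_{abxy}(MB_\tau G)_{ab}\tilde R_{xy}$ and $f_\tau=\xi_\tau g_\tau$. Give the term $(\tau,a,b,x,y)$ the mass $|w_{abxy}|\pi_{a\tau}/D$, and call it exceptional if $b\subset\tau$ or $x\cup y\subset\tau$. By \eqref{eq:pi} the total mass is $O(1)$. The exceptional terms have mass $O(1/n)$, and so do the terms in which $\tau$ contains a given cell.

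For a non-exceptional term, $(MB_\tau G)_{ab}\tilde R_{xy}$ and its first two $\partial_\tau$-derivatives have size $\prec\pi_{a\tau}$. For an exceptional term, the product has size $\prec q\pi_{a\tau}$ and its derivatives have size $\prec q^2\pi_{a\tau}$. So the remainders in \eqref{eq:rem} have total size $\prec1/q$, and
\begin{equation}\label{eq:T1}
\frac1D\sum_\tau[\nabla_\tau f_\tau]\prec1,\qquad\frac1D\sum_{\tau\supset c}[\nabla_\tau f_\tau]\prec\frac1q\quad\text{for every }c .
\end{equation}

Now apply \eqref{eq:SD} with $F=\tilde R_{xy}$ and sum against $w$. By \eqref{eq:Z}, the first term is $\simeq\sum wR_{ab}\tilde R_{xy}$. In the second term insert \eqref{eq:dR}, whose last two summands contribute $\simeq0$. The summand with $(B_\tau)_{xy}$ involves a single $\tau$, so $MB_\tau G$ may be replaced by $\mu mB_\tau$. It gives $-\mu m\tilde m^2\E[H_{ab}H_{xy}]$. The summand with $(B_\tau\tilde R)_{xy}$ requires $\tau\supset x$. By \eqref{eq:pi}, only the case $x=a$ and the part $\mu I$ of $M$ matter. Replacing $G$ by $R$ affects only exceptional terms, so this summand gives $-\mu\tilde m\delta_{ax}T_a^{by}$. The remaining summand is symmetric to it. As $m-\mu$ is small, we conclude that $Z\simeq\sum_\tau\xi_\tau\nabla_\tau f_\tau$.

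Apart from its last term, $Z$ is a combination of products of two entries, with total mass $O(1)$. The products in which a given cell outside $\mathcal H$ is an index have mass $O(1/n)$. So do those in which any given cell is the first index of a factor. By \eqref{eq:dR}, $[\nabla_\tau Z]\prec1$ for all $\tau$, and $[\nabla_\tau Z]\ll1$ if $\tau$ has no face in $\mathcal H$. Together with \eqref{eq:T1}, this verifies the hypotheses of Lemma \ref{lem:conc} for $\ell_{ij}Z$, $\ell_{ij}f_\tau$ and $Y=q^{-c}\Lambda_i\tilde\Lambda_j$, with $c$ small enough.
\end{proof}

\begin{cor}\label{cor:T}
Put $t_\tau=\Tr B_\tau G=\Tr B_\tau R$ and $\psi(u)=2u^3/(d-u)$.
\begin{enumerate}
\item The entries of $\Pi R$ are negligible.
\item $D^{-1}\sum_\tau(\ell_i(B_\tau R)_{ab})^2\le CK\Lambda_i^2$.
\item We have
\begin{equation}\label{eq:cov}
\frac1{ND}\sum_\tau t_\tau\tilde t_\tau\simeq\frac{2u}{N^2}\Tr R\tilde R+\frac{\beta u^2+\psi(u)}D .
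\end{equation}
\end{enumerate}
\end{cor}

\begin{proof}
For (1), fix $c$ and $b=y$, take $\tilde z=z$, and use the weights $\Pi_{ca}\Pi_{cx}$. The terms with $T$ have mass $O(1/n)$, and $\sum w\,\E[H_{ab}H_{xb}]=O(n^{-2})$. Applying $\ell_{ii}$ gives $(\ell_i(\Pi R)_{cb})^2\ll\Lambda_i^2$.

Next fix $c,b,y$ and use the weights $D^{-1}\sum_\tau(B_\tau)_{ca}(B_\tau)_{cx}$. We get $T_c^{by}\simeq u(ST^{by})_c+u^2\Gamma_c^{by}$, where
\[
\Gamma_c^{by}=D^{-2}\sum_{\tau,\tau'}(B_\tau B_{\tau'})_{cb}(B_\tau B_{\tau'})_{cy}=O(1/n).
\]
The average of $T^{by}_c$ over $c$ is $N^{-1}(R\Sigma\tilde R)_{by}$, and by (1) we may omit $\Sigma$. So \eqref{eq:Theta} gives
\begin{equation}\label{eq:Tsol}
T_c^{by}\simeq N^{-1}(R\tilde R)_{by}+u^2(\Theta_u\Gamma^{by})_c .
\end{equation}
Take $\tilde z=z$ and $y=b$, apply $\ell_{ii}$, and use \eqref{eq:ward} and $\theta_i^2/n\le C\Lambda_i^2$. This proves (2).

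For (3), use the weights $(ND)^{-1}\sum_\tau(B_\tau)_{ab}(B_\tau)_{xy}$. The expectation term contributes $\beta u^2/D$. The two terms with $T$ are equal, and we insert \eqref{eq:Tsol} in them. Its first part gives $2uN^{-2}\Tr\Sigma R\tilde R$, where $\Sigma$ may again be omitted. For $b\ne y$ we have $\Gamma^{by}_c=O(n^{-2})$. So the second part gives $2u^3(S\Theta_u\Gamma^{bb})_b$, which does not depend on $b$.

Adjacent cells have $n-2$ common neighbors, and other distinct cells have $O(1)$. Hence $\Gamma_c^{bb}=(dD)^{-1}+O(n^{-2})$ for $c$ adjacent to $b$, and $\Gamma_c^{bb}=O(n^{-2})$ for all other $c\neq b$. At time $t+1$, the walk started at $b$ is adjacent to $b$ with probability $d^{-t}+O(t/n)$, and is at $b$ with probability $O(1/n)$. Truncating \eqref{eq:Theta} at $t=C\log n$ gives
\[
(S\Theta_u\Gamma^{bb})_b\simeq\frac1{dD}\sum_{t\ge0}\Big(\frac ud\Big)^t=\frac1{D(d-u)}.\qedhere
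\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

We first show that \eqref{eq:H} improves itself. Fix $a,b,i$ and drop the index $i$. Apply Lemma \ref{lem:conc} to
\[
Z=\ell\big((R-m^2\cS_0[R])_{ab}+(m-\mu)\delta_{ab}\big),\qquad f_\tau=\xi_\tau\ell g_\tau,\qquad g_\tau=-(MB_\tau G)_{ab}.
\]
We have $|\ell\partial_\tau^jg_\tau|\le Cq\Lambda\pi_{a\tau}$ for $j\le2$, and $|\nabla_\tau Z|\le Cq\Lambda$. By \eqref{eq:rem}, \eqref{eq:SD} and \eqref{eq:Z}, $|Z-\sum\xi_\tau\nabla_\tau f_\tau|\le C\Lambda$.

If $b\ne a$, the cells $\tau\supset b$ contribute at most $Cq^2\Lambda^2/n\le C\Lambda^2$ to $D^{-1}\sum|\nabla_\tau f_\tau||\nabla_\tau Z|$. In all other cases, \eqref{eq:dR} and $(B_\tau)_{aa}=0$ give
\[
|\nabla_\tau f_\tau|\le CK\Lambda\pi_{a\tau},\qquad|\nabla_\tau Z|\le C\Lambda+2|\ell(mB_\tau R)_{ab}| .
\]
Here we used that, in $\cS[R]_{aa}$, the entries with an index in $\tau$ have mass $O(1/n)$. By Cauchy--Schwarz and Corollary \ref{cor:T}(2), the whole sum is at most $CK^{3/2}\Lambda^2$. So we may take $Y=CK^{3/4}\Lambda$, and we obtain $|Z|\le CkK^{3/4}\Lambda$.

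This bounds the off-diagonal part $R^o$ of $R$. For the vector $r=(R_{aa})_a$ we have $\cS[R]_{aa}=(Sr)_a+\cS[R^o]_{aa}$. Hence the same bound holds for the entries of $(I-m^2S)r+(m-\mu)\mathbf 1$. Since $Jr=0$, applying $J$ bounds $m-\mu$, and applying $\Theta_{m^2}$ bounds $r$. Thus \eqref{eq:H} holds with $K/\log N$ in place of $K$.

Next we show that if this improved bound holds on a vertical line for $\eta\ge\eta'$, then \eqref{eq:H} holds for $\eta\ge\eta'(1-\log^{-2}N)$. As functions of $\eta$, both $\ell R_{ab}$ and $\ell(m-\mu)$ extend holomorphically to $|\eta-\eta'|<\eta'/2$, where they are at most $C/\eta'$. On $|\eta-\eta'|\le\eta'/4$ they are therefore within $(N\eta')^{-1}\le C\Lambda$ of polynomials of degree $O(\log N)$. By Harnack's inequality, $\Lambda$ varies by a bounded factor on this interval. By the extremal property of Chebyshev polynomials, the maximum of such a polynomial on $[\eta'(1-\log^{-2}N),\eta']$ is at most $C$ times its maximum on $[\eta',5\eta'/4]$. This proves the claim.

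For $\eta\ge N^2$ the improved bound is deterministic, because $\|H+\omega\Pi\|\le Cn/q$. Alternating the two steps $O(\log^3N)$ times covers $\mathbf D$. The total failure probability is at most $N^{C\log^3N}e^{-c\log^{10}N}$. \qed

\section{A self-consistent equation to all orders}\label{sec:sce}

\subsection{Reduction of monomials}

Put $\zeta=z-2$, $v=m+1$ and $V=G+I=vI+R$. In this subsection $\zeta$, $v$ and $R_{ab}=R_{ba}$ are formal variables. We consider real polynomials in them, of degree $O(\log^2N)$. For $\delta\in[q^{-2/5},q^{-1/10}]$, let $\|F\|$ be the sum of the absolute values of the monomials of $F$ at $\zeta=\delta^2$ and $v=R_{ab}=\delta$. The symbols $O$ and $O_\prec$ refer to this norm. The norm of a matrix of polynomials is the sum of the norms of its entries. None of the polynomials constructed below depends on $\delta$.

Define $\partial_\tau$ on polynomials as the derivation with $\partial_\tau\zeta=0$, $\partial_\tau v=-\langle GB_\tau G\rangle$ and \eqref{eq:dR}. Then $\|\partial_\tau v\|\le C\delta^2$ and $\|\partial_\tau F\|\le C\deg(F)\|F\|/\delta$.

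Let $M_*=(\omega\Pi-2+\Sigma)^{-1}$. Both $-M_*$ and $M_0:=-\Sigma M_*$ have the form $(1+O(1/n))I+O(1)\Pi$. Let $\kappa_j$ be the cumulants of $\xi_\tau$. They satisfy $\kappa_2=1/D$, $\kappa_3=(1-2p)/(Dq)$ and $|\kappa_{j+1}|/j!\le C^jq^{1-j}/D$. Put $r=\lceil\log N\rceil$. For a matrix of polynomials $F$, define
\begin{equation}\label{eq:f}
g_\tau=-\sum_{a,b}(M_*B_\tau G)_{ab}F_{ab},\qquad f_\tau=\xi_\tau g_\tau-\sum_{j=1}^r\frac{\kappa_{j+1}}{j!}\partial_\tau^jg_\tau .
\end{equation}
The resolvent satisfies $-M_*HG=G-M_*-\zeta M_*G-M_*\Sigma G$. Hence $\sum_\tau f_\tau$ is the value of the polynomial
\begin{align*}
\cL F={}&\sum_{a,b}\big(G-M_*-\zeta M_*G-M_*\cS[V]G\big)_{ab}F_{ab}\\
&+\frac1D\sum_{a,b,\tau}(M_*B_\tau G)_{ab}\,\partial_\tau F_{ab}-\sum_\tau\sum_{j=2}^r\frac{\kappa_{j+1}}{j!}\partial_\tau^jg_\tau .
\end{align*}
In this section $T_a^{by}$ is taken with $\tilde R=R$.

\begin{lem}\label{lem:step}
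Let $F$ be a monomial, regarded as a matrix whose only nonzero entry is at $(a,b)$. Then
\[
\cL F=(R-\cS_0[R])_{ab}F-\sum_y(1+\delta_{ay})T_a^{by}\frac{\partial F}{\partial R_{ay}}+O_\prec(\delta^2\|F\|).
\]
\end{lem}

\begin{proof}
Note that $1/n\le Cq^{-2}\le C\delta^5$. The bracket in the definition of $\cL F$ equals $(V-\cS_0[V])_{ab}+O(\delta^2)$, and $V-\cS_0[V]=R-\cS_0[R]$. The terms with $j\ge3$ have total norm $\prec q^{-2}\delta^{-3}\|F\|\le\delta^2\|F\|$.

In the other terms, discard every $\tau$ that has a face, different from $a$, among $b$ and the indices of $F$. By \eqref{eq:pi} this costs $\prec n^{-1}\delta^{-2}\|F\|$. For the remaining $\tau$ we have
\[
\|(M_*B_\tau G)_{ab}\|\le C\delta\pi_{a\tau},\qquad\|\partial_\tau F\|\prec\|F\|,\qquad\|\partial_\tau^2F\|\prec\|F\|/\delta .
\]
So the term $j=2$ has norm $\prec\|F\|/q$. For these $\tau$, \eqref{eq:dR} also gives
\[
\partial_\tau F=\sum_y(1+\delta_{ay})(B_\tau R)_{ay}\frac{\partial F}{\partial R_{ay}}+O_\prec(\delta\|F\|).
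\]
The main term vanishes unless $\tau\supset a$. In its contribution we may therefore replace $M_*B_\tau G$ by $-B_\tau R$, which gives the stated formula.
\end{proof}

\begin{lem}\label{lem:reduce}
Let $\Phi$ be a monomial that contains an entry of $R$. Modulo the relation $\Tr R=0$,
\[
\Phi=\cL F+\frac1N\sum_{b,y}(R^2)_{by}U_{by}+\Phi',\qquad\|F\|\prec\frac{\|\Phi\|}\delta,\quad\|U\|\prec\frac{\|\Phi\|}{\delta^2},\quad\|\Phi'\|\prec\delta\|\Phi\|,
\]
and all degrees are at most $\deg\Phi+r+2$.
\end{lem}

\begin{proof}
Write $\equiv$ for equality up to $\cL F+\Phi'$ with the stated bounds. Apply Lemma \ref{lem:step} to a factor $R_{ab}$ of $\Phi$. It shows that $\Phi$ is equivalent to a sum of $O(\deg\Phi)$ terms of the form
\[
\phi_a=\cS[Y]_{aa}\Phi_0,\qquad\text{where}\quad Y_{cc'}=R_{cc'}\quad\text{or}\quad Y_{cc'}=R_{cb}R_{c'y},
\]
and $\Phi_0$ is a monomial. Fix $Y$ and $\Phi_0$, and now let $a$ range over all cells.

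Suppose that $c$ differs from $b$, from $y$ and from the indices of $\Phi_0$. Lemma \ref{lem:step}, with $c$ in the role of $a$, gives $Y_{cc'}\Phi_0\equiv\delta_{cc'}\phi_c$. The excluded cells $c$ carry mass $\prec1/n$ in each $\cS[Y]_{aa}$. Hence $\phi_a\equiv(S\phi)_a$ for every $a$. Applying $\Theta_1$ gives
\[
\phi_a\equiv(J\phi)_a=\langle\Sigma Y\rangle\Phi_0\equiv\langle Y\rangle\Phi_0 .
\]
The last step uses $\Sigma_{cc}=1$ and the relation above for $c\ne c'$. Finally, $\langle Y\rangle$ equals $\langle R\rangle=0$ or $N^{-1}(R^2)_{by}$.
\end{proof}

\begin{prop}\label{prop:P}
Put $\zeta_1=-(d-1)(1-2p)/q$. There are a real polynomial $P(\zeta,v)$ and matrices of polynomials $F,U$, of degree $O(\log^2N)$, such that modulo $\Tr R=0$,
\[
\cL F=P+W+O(N^{-100}),\qquad W=\frac{\Tr R^2}{N^2}+\frac1N\sum_{b,y}(R^2)_{by}U_{by},
\]
and
\begin{equation}\label{eq:Pnorm}
\|P-(v^2-\zeta+\zeta_1)\|\prec\delta^3,\qquad\|F-\Sigma/N\|\prec\delta,\qquad\|U\|\prec\delta .
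\end{equation}
Moreover, $F$ is equivariant under permutations of $[n]$.
\end{prop}

\begin{proof}
Start with $F=\Sigma/N$, for which $g_\tau=\langle M_0B_\tau G\rangle$. The terms linear in $V$ cancel up to $O(1/n)$, because $\langle\Sigma V\rangle=\langle\cS[V]\rangle$. The term $j=2$ equals $\kappa_3N^{-1}\sum_\tau\Tr B_\tau^3+O(\delta/q)=\zeta_1+O(\delta^3)$. Hence
\[
\cL(\Sigma/N)=\zeta_1-\zeta+\langle M_0\cS[V]V\rangle+O_\prec(\delta^3).
\]
Expand $V=vI+R$. The part of $\langle M_0\cS[V]V\rangle$ without $R$ is $v^2(1+O(1/n))$. Apply Lemma \ref{lem:reduce} to the other monomials. Those linear in $R$ give $U=0$. The quadratic part is
\[
\frac1{ND}\sum(M_0)_{xa}(B_\tau)_{ac}R_{cc'}(B_\tau)_{c'a'}R_{a'x}.
\]
If $x\ne c'$, then $c'$ is not an index of $R_{a'x}$, and reducing at $c'$ gives $U=0$. The terms with $x=c'$ add up to $N^{-1}\sum_aT_a^{aa}+O(1/n)$. By the proof of Lemma \ref{lem:reduce}, this reduces to $N^{-2}\Tr R^2$.

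We are left with a remainder of norm $\prec\delta^3$. Move its monomials without $R$ into $P$, apply Lemma \ref{lem:reduce} to the others, and repeat. Each round multiplies the norm of the remainder by $O_\prec(\delta)$, and raises the degree by at most $r+2$. After $r$ rounds the remainder has norm at most $N^{-100}$.

Permutations of $[n]$ act by signed permutation matrices. They preserve the norm and commute with $\cL$. Averaging the identity over this action makes $F$ equivariant and leaves $P$ unchanged.
\end{proof}

\subsection{Bounding the error in the equation}

From now on $\delta=q^{-1/10}$, and $f_\tau,g_\tau$ are given by \eqref{eq:f} for the matrix $F$ of Proposition \ref{prop:P}. We evaluate all polynomials at the resolvent, on the domain
\[
\mathbf D_0=\{z:\ |z-2|\le\delta^2/2,\ \eta\ge N^{-7/10}\},
\]
and write $\cP(z)=P(z-2,m(z)+1)$. Subscripts on $P$ denote partial derivatives. All values are deterministically at most $\exp(C\log^3N)$. Thus the complements of events of high probability can be ignored, both in expectations and in Lemma \ref{lem:conc}.

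By \eqref{eq:H} and \eqref{eq:msc}, w.h.p.\ $|v|,|R_{ab}|\le\delta$ on $\mathbf D_0$. Also $c\eta/\delta\le\gamma\le C\delta$, because $\im m/\eta$ decreases in $\eta$ and $\im m\asymp\delta$ at height $\delta^2$. Hence every polynomial $\Phi$ satisfies
\begin{equation}\label{eq:eval}
|\Phi|\le\|\Phi\|,\qquad\im\Phi\prec\gamma\|\Phi\|/\delta .
\end{equation}
If $g_\tau$ were a polynomial in $\xi_\tau$ of degree at most $r$, the cumulant formula would give $\E_\tau f_\tau=0$. Taylor's theorem therefore gives $|\E_\tau f_\tau|\le(C/q)^r\|\partial_\tau^{r+1}g_\tau\|\le N^{-100}$. By \eqref{eq:ibp} we obtain, w.h.p.,
\begin{equation}\label{eq:master}
\cP(z)+W(z)=\frac1N\sum_\tau\xi_\tau\mathfrak g_\tau(z)+O(N^{-10}),\qquad\mathfrak g_\tau:=N\nabla_\tau f_\tau .
\end{equation}
The function $\mathfrak g_\tau$ is holomorphic in $z$ and does not depend on $\xi_\tau$. From \eqref{eq:ward} and $\langle R^2\rangle=m'-m^2$ we get
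\begin{equation}\label{eq:W}
W=m'/N+O_\prec(\delta\Psi^2),\qquad W\prec\Psi^2 .
\end{equation}

We will often pass from imaginary parts to derivatives. If $h$ is holomorphic, the Schwarz integral formula expresses $\eta h'(z)$ as an integral of $\im h$ over the circle $|z'-z|=\eta/2$, against a complex measure of bounded mass. On this circle $\gamma,\Psi,\Lambda_i$ vary by bounded factors. In particular, a relation $\simeq$ may be differentiated in either variable, with $\Lambda_1/\eta$ as the error scale in that variable. All circles used in Section \ref{sec:edge} lie in $\mathbf D_0$ or in its reflections.

\begin{lem}\label{lem:grad}
Put $\hat t_\tau=t_\tau+\beta m^2\xi_\tau$ and $b_0=(1-2p)/q$. On $\mathbf D_0$,
\begin{gather}
\mathfrak g_\tau=\hat t_\tau-\beta b_0+o_*(\Lambda_0),\qquad\im\mathfrak g_\tau=\im t_\tau+O_\prec(\gamma/q)+o_*(\Lambda_1),\label{eq:g}\\
N\nabla_\tau m=-\hat t_\tau^{\,\prime}+\beta b_0mm'+o_*(\Lambda_1/\eta).\label{eq:dm}
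\end{gather}
In particular $\im\mathfrak g_\tau\prec\Lambda_1$ and $\nabla_\tau m\prec\Lambda_1/(N\eta)$.
\end{lem}

\begin{proof}
Split $g_\tau=g_\tau^0+g_\tau^1$ according to $F=\Sigma/N+(F-\Sigma/N)$. By Corollary \ref{cor:T}(1), $Ng_\tau^0=\Tr M_0B_\tau G$ differs from $t_\tau$ by a negligible quantity. The $\partial_\tau$-derivative of each of them is $-\beta m^2$ plus a small quantity. So, at the point $x$ of the segment of $\xi_\tau$, both equal $\hat t_\tau-\beta m^2x$ up to a negligible quantity. The midpoint of the segment is $b_0/2$. Since $N\partial_\tau m=-t_\tau'$, this gives \eqref{eq:dm}. It also gives
\[
N\nabla_\tau(\xi_\tau g_\tau^0)=\hat t_\tau-\beta m^2b_0+\text{negligible},
\]
which has the form required in \eqref{eq:g}, because $m^2=1+O(\delta)$.

By equivariance, the norms of $g^1_\tau$ and of its derivatives do not depend on $\tau$. Averaging over $\tau$ and using \eqref{eq:pi} gives $N\|g_\tau^1\|\prec\delta^2$ and $N\|\partial_\tau g_\tau^1\|\prec\delta$. It also shows that the monomials of $Ng_\tau^1$ without $R$ have total norm $\prec\delta/n$. From each other monomial extract one entry of $R$, and use \eqref{eq:eval} for the rest. This gives
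\[
Ng_\tau^1\prec\delta\Lambda_0,\qquad\im Ng_\tau^1\prec\delta\Lambda_1+\gamma\Lambda_0\prec\delta\Lambda_1+\gamma/q .
\]
By \eqref{eq:eval}, $N\xi_\tau\partial_\tau g_\tau^1\prec\delta/q$, and its imaginary part is $\prec\gamma/q$. Finally, $N\partial_\tau$ applied to the sum over $j$ in \eqref{eq:f} has norm $\prec D^{-1}\delta^{-2}$, so it is negligible.
\end{proof}

\begin{prop}\label{prop:flat}
If the disc $|z'-z|\le\eta/2$ lies in $\mathbf D_0$, then
\[
\eta\,\cP'(z)\prec Y:=\Lambda_1\sqrt{\frac{|P_v|+\gamma}{N\eta}} .
\]
\end{prop}

\begin{proof}
We have $Y\ge\Lambda_1\Psi\ge\Psi^2$. By \eqref{eq:master} and \eqref{eq:W}, $\im\cP=\sum_\tau\xi_\tau\nabla_\tau\im f_\tau+O_\prec(Y)$. Lemma \ref{lem:grad} gives $D^{-1}\sum_\tau|\nabla_\tau\im f_\tau|\prec\Lambda_1$ and
\begin{equation}\label{eq:dP}
\nabla_\tau\cP\prec\frac{(|P_v|+\gamma)\Lambda_1}{N\eta}=\frac{Y^2}{\Lambda_1},\qquad\nabla_\tau Y\prec\frac Y{N\eta}\le\frac{Y^2}{\Lambda_1}.
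\end{equation}
Also $Y\le\Lambda_1$. Lemma \ref{lem:conc}, with control parameter $(\log N)^CY$, gives $\im\cP\prec Y$ on $\mathbf D_0$. Moreover
\begin{equation}\label{eq:dPv}
\frac d{dz}P_v=P_{vv}m'+P_{v\zeta}\prec\frac\gamma\eta ,
\end{equation}
so $Y$ varies on the disc by a factor $\prec1$. The Schwarz formula completes the proof.
\end{proof}

\section{The asymptotic behavior of the extreme eigenvalues}\label{sec:edge}

We use the following scales:
\[
\rho=N^{-2/3},\qquad\sigma=q^{-1}N^{-1/2},\qquad\eta_1=q\rho,\qquad\eta_0=\delta^2/100,\qquad z_0=2+\ii\eta_0 .
\]

\subsection{Locating the edge}

By \eqref{eq:Pnorm} and Rouch\'e's theorem, for $|z-2|\le\delta^2/2$ the equation $P_v(z-2,v)=0$ has a unique solution $v_*(z)$ with $|v_*|\le\delta$. It is real for real $z$, and $v_*'\prec1$. Put $P_*(z)=P(z-2,v_*(z))$. Then
\begin{equation}\label{eq:normal}
P_*'=-1+O_\prec(\delta),\qquad\cP=P_*+(1+O_\prec(\delta))(v-v_*)^2,\qquad P_v=(2+O_\prec(\delta))(v-v_*).
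\end{equation}
Let $\mathsf L$ be the real zero of $P_*$. It is deterministic, and \eqref{eq:Pnorm} for the weight $q^{-2/5}$ gives
\begin{equation}\label{eq:Lvalue}
\mathsf L=2+\zeta_1+O_\prec(q^{-6/5}).
\end{equation}

By \eqref{eq:KR}, $\|H\|\le2+q^{-1/4}$ w.h.p. By Weyl's inequalities, all eigenvalues of $H+\omega\Pi$ are then at most $2+q^{-1/4}$, except that if $\omega>0$ exactly $\binom{n-1}{d-1}$ of them exceed $4$. Let $\ee$ be the largest eigenvalue below $3$. If $\ee<2-\eta_0$, then $\im m(2-\eta_0/2+\ii\rho)\le4\rho/\eta_0^2$, which contradicts \eqref{eq:msc}. So $|\ee-2|\le\eta_0$ w.h.p.

\begin{prop}\label{prop:rigid}
Suppose that $\rho\prec\eta\le\eta_0$, $|z-\ee|\prec\eta$ and $|z-2|\le5\eta_0$. Then
\[
\gamma+|P_v|\prec\sqrt\eta,\qquad\eta\,\cP'(z)\prec\sigma\eta^{1/4}+\frac1{N\sqrt\eta}.
\]
\end{prop}

\begin{proof}
First take $z=\ee+(2+\ii)\eta$ with $\rho\le\eta\le\eta_0$. Every eigenvalue $\lambda$ has $|\re(\lambda-z)|\ge2\eta$, so $\re(\lambda-z)^{-2}\ge\frac35|\lambda-z|^{-2}$. The eigenvalue $\ee$ alone gives $\im m\ge(5N\eta)^{-1}$. Hence $|m'|\ge c\gamma/\eta$. By \eqref{eq:eval}, $\im P_v=2\im m+O_\prec(\delta\gamma)$, so $\gamma\le C|P_v|$. Since $\cP'=P_\zeta+P_vm'$ and $\Lambda_1\le2\gamma$, Proposition \ref{prop:flat} yields
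\[
|P_v|\gamma\prec\eta+\gamma\sqrt{|P_v|/(N\eta)} .
\]
Thus $|P_v|\gamma\prec\eta$ or $|P_v|\prec(N\eta)^{-1}\le\sqrt\eta$. In both cases $\gamma\prec\sqrt\eta$. At $\eta=\rho$ we have $\gamma\ge\sqrt\rho$, so in both cases $P_v\prec\sqrt\rho$ there.

Harnack's inequality extends $\gamma\prec\sqrt\eta$ to all $z$ in the statement. Integrating \eqref{eq:dPv} from $\ee+(2+\ii)\rho$ then gives $P_v\prec\sqrt\eta$. The last bound follows from Proposition \ref{prop:flat}.
\end{proof}

We now define the random center. On the interval $|E-\ee|\le\eta_1$, consider the function
\[
h(E)=\re\cP(E+\ii\eta_1)-P_*(E).
\]
By Proposition \ref{prop:rigid} and \eqref{eq:normal}, $h'=1+o_*(1)$ and $\cP(\ee+\ii\rho)-P_*(\ee)\prec\rho$. Integrating $\cP'$ from height $\rho$ to height $\eta_1$ gives $h(\ee)\prec\rho$. So w.h.p.\ $h$ has a unique zero $\cE$ in the interval. On the exceptional event we put $\cE=2$.

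\begin{lem}\label{lem:center}
Put $\mathcal X=-\re\cP(z_0)$. Then
\[
\cE-\ee\prec\rho,\qquad\cE-\mathsf L=(1+o_*(1))\mathcal X+o_*(\sigma+\rho),\qquad\nabla_\tau\cE\ll1/N .
\]
\end{lem}

\begin{proof}
The first bound follows from the construction. Integrating $\cP'$ from $\cE+\ii\eta_1$ up to height $\eta_0$, and then across to $z_0$, gives
\[
P_*(\cE)+\mathcal X\prec\sigma\eta_0^{1/4}+N^{-1}\eta_1^{-1/2}\ll\sigma+\rho .
\]
With \eqref{eq:normal}, this gives the second bound.

Flipping one $\chi_\tau$ changes probabilities by a factor of at most $D$. So w.h.p.\ all our estimates also hold after any single flip. A unit eigenvector $\mathbf u$ with eigenvalue $\lambda$ near $2$ satisfies $\mathbf u_a^2\le\eta\im G_{aa}(\lambda+\ii\eta)\le C\eta$ at $\eta=N^{-3/4}$, along the whole segment of $\xi_\tau$. Hence a flip moves $\ee$ by at most $N^{-3/4}$, and the new value of $\cE$ lies in the interval above. On that interval, \eqref{eq:dP} and Proposition \ref{prop:rigid} give $\nabla_\tau h\prec q^{-3/4}/N$. Since $h'\ge1/2$, the third bound follows.
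\end{proof}

\subsection{The Gaussian component}

A superscript $+$ refers to $H+\omega\Pi$. A superscript $-$ refers to the same construction for $-(H+\omega\Pi)$, whose resolvent is $-G(-z)$.

\begin{prop}\label{prop:clt}
The vector $\sigma^{-1}(\mathcal X^+,\mathcal X^-)$ converges in law to $(\cG^+,\cG^-)$.
\end{prop}

\begin{proof}
At $z_0$ we have $\gamma\asymp|P_v|\asymp\delta$ and $\Psi^2\asymp(N\delta)^{-1}$. Hence $\Psi\ll\delta/q$, $\Lambda_0\asymp1/q$ and $\Lambda_1\asymp\delta/q$. Also $P_vm'=1+o_*(1)$, by Proposition \ref{prop:rigid}. Changing the sign of the matrix reverses the signs of $\xi_\tau$, $b_0$ and $\nabla_\tau$. So \eqref{eq:dm} gives
\begin{equation}\label{eq:dPpm}
N\nabla_\tau\cP^\pm(z_0)=\mp\frac{\hat t^{\,\prime}_\tau}{m'}(\pm z_0)-\beta b_0+o_*(1/q),
\end{equation}
and this is $\prec1/q$.

Let $z,\tilde z$ be within $\eta_0/2$ of $\pm2+\ii\eta_0$. Expanding the definition of $\hat t_\tau$ gives
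\[
\frac1{ND}\sum_\tau\hat t_\tau(z)\hat t_\tau(\tilde z)=\frac1{ND}\sum_\tau t_\tau\tilde t_\tau+\frac\beta D\big(m^2\langle H\tilde G\rangle+\tilde m^2\langle HG\rangle+u^2\langle H^2\rangle\big).
\]
Here $\langle HG\rangle=1+zm-\omega\langle\Pi G\rangle$. The quantity $1+zm+m^2$ is small, $\langle\Pi G\rangle$ is negligible, and $|\omega|/D\le C/q$. By \eqref{eq:bern}, the last term of the display is therefore $\simeq-\beta u^2/D$. By \eqref{eq:ward}, the trace in \eqref{eq:cov} is $\simeq0$ at these points. Hence
\[
\frac1{ND}\sum_\tau\hat t_\tau(z)\hat t_\tau(\tilde z)\simeq\frac{\psi(u)}D .
\]
Moreover, $(ND)^{-1}\sum_\tau\hat t_\tau=(n/D)\langle\Pi R\rangle+\beta m^2(ND)^{-1}\sum_\tau\xi_\tau$ is negligible.

Differentiate in $\tilde z$ and use \eqref{eq:g} and \eqref{eq:dPpm}. Since $m(z_0)=-1+o_*(1)$, and $u=\pm1+o_*(1)$ for $\tilde z=\pm z_0$, we get
\[
\frac1{ND}\sum_\tau\mathfrak g_\tau(z_0)\nabla_\tau\cP^\pm(z_0)=\frac1N\Big(\beta b_0^2\pm\frac{\psi'(\pm1)}D\Big)+o_*(\sigma^2)=\sigma^2(c_\pm+o_*(1)).
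\]
Here
\[
c_\pm=\beta(1-2p)^2\pm p(1-p)\psi'(\pm1),\qquad\psi'(\pm1)=\frac{6d\mp4}{(d\mp1)^2}.
\]
The same holds if either factor in the sum is conjugated, and hence for their real parts.

Let $\Phi=\exp(\ii(x_+\mathcal X^++x_-\mathcal X^-)/\sigma)$. By \eqref{eq:dPpm}, $\nabla_\tau\mathcal X^\pm/\sigma\prec N^{-1/2}$, so $\nabla_\tau\Phi$ obeys the chain rule up to $O_\prec(1/N)$. Also $W(z_0)\ll\sigma$. Now \eqref{eq:master} and \eqref{eq:ibp} give
\[
\sigma^{-1}\E[\mathcal X^+\Phi]=\ii(c_+x_++c_-x_-)\E\Phi+o(1),
\]
locally uniformly in $x_\pm\in\mathbb R$. The symmetric identity holds for $\mathcal X^-$. Integrating these differential equations for $\E\Phi$ proves the claim.
\end{proof}

\subsection{The loop equations}

Let $x_i=(\lambda_i-\cE)/\rho$, where the $\lambda_i$ are the eigenvalues of $H+\omega\Pi$. Define
\[
s(w)=N^{1/3}\big(m(\cE+\rho w)+1-v_*(\cE)\big).
\]
This equals $\sum_i(x_i-w)^{-1}$ plus a real random constant. Fix $C_2\ge1$ such that w.h.p.\ $|\cE-\ee|\le\rho\log^{C_2}N$.

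\begin{prop}\label{prop:loop}
Let $\varphi$ be a fixed smooth function of $\mathcal X^\pm/\sigma$ and of finitely many values of $s^-$, bounded together with its first two derivatives. Fix $k\ge0$. Let $w,w_1,\dots,w_k$ be points whose moduli and inverse distances to $\mathbb R$ are at most $2\log^{C_2}N$. Then
\[
\big|\E[\varphi\,\mathcal Q_s(w;w_1,\dots,w_k)]\big|\le C_{k,\varphi}\,q^{-c}\,\E\Big(1+\sum_j|s(w_j)|\Big)^k .
\]
\end{prop}

\begin{proof}
By conjugation we may assume $\im w>0$. Put $z=\cE+\rho w$, $z_j=\cE+\rho w_j$ and $\hat z=\cE+\ii\eta_1$. For a holomorphic function $h$, write
\[
\Delta h=h(z)-\re h(\hat z)=\int_{\hat z}^zh'+\ii\im h(\hat z).
\]
We integrate vertically down to $\cE+\ii\rho$, and then along a segment. By the Schwarz formula, $\Delta h$ is an integral of $\im h$ against a complex measure of mass $\prec1$. By Proposition \ref{prop:rigid}, on the support of this measure we have $\Lambda_1\prec\sqrt\rho$ and $\gamma/q\ll\sqrt\rho$. The functional $h\mapsto\rho h'(z_j)$ has a representation with the same properties. Lemmas \ref{lem:grad} and \ref{lem:center} therefore give
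\begin{equation}\label{eq:micro}
\Delta\mathfrak g_\tau=\Delta t_\tau+o_*(\sqrt\rho),\qquad\nabla_\tau s(w_j)=-\rho t_\tau'(z_j)+o_*(\sqrt\rho),
\end{equation}
and both are $\prec\sqrt\rho$. In the second formula, the motion of $\cE$ contributes $O_\prec(N^{1/3}\rho^{-1/2}|\nabla_\tau\cE|)\ll\sqrt\rho$. The quantity $\Delta\mathfrak g_\tau$ depends on $\xi_\tau$ only through $\cE$, so
\begin{equation}\label{eq:micro2}
\nabla_\tau(\Delta\mathfrak g_\tau)\prec\rho^{-1/2}|\nabla_\tau\cE|\ll\rho .
\end{equation}

By the definition of $\cE$ we have $\re\cP(\hat z)=P_*(\cE)$. Also $\Psi(\hat z)^2\ll\rho$. So \eqref{eq:normal} and \eqref{eq:W} give
\[
\Delta(\cP+W)=\rho\big(s(w)^2-w+s'(w)+o_*(1)\big).
\]
Put $\Phi=\varphi\prod_js(w_j)$. Apply $\Delta$ to \eqref{eq:master}, multiply by $\Phi/\rho$, and use \eqref{eq:ibp} and \eqref{eq:micro2}. Up to the error allowed in the statement,
\begin{equation}\label{eq:loop1}
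\E\big[(s(w)^2+s'(w)-w)\Phi\big]=\frac1{\rho ND}\sum_\tau\E[\Delta\mathfrak g_\tau\,\nabla_\tau\Phi].
\end{equation}
A flip changes each argument of $\Phi$ by $O_\prec(\sqrt\rho)$. We may thus expand $\nabla_\tau\Phi$ by the chain rule, within the same error. The arguments $\mathcal X^\pm/\sigma$ do not contribute, since their gradients are $\prec N^{-1/2}\ll\sqrt\rho$.

For the argument $s(w_j)$, use \eqref{eq:micro}. Apply $\Delta$ to the first variable in \eqref{eq:cov}, and $\rho\partial_{\tilde z}$ at $\tilde z=z_j$ to the second. The error in \eqref{eq:cov} contributes $o_*(\rho)$. So does its last term, because $\gamma\tilde\gamma/D\ll\rho$. By \eqref{eq:ward},
\begin{equation}\label{eq:trace}
\frac{\Tr R\tilde R}{N^2}=\frac1N\Big(\frac{m-\tilde m}{z-\tilde z}-m\tilde m\Big)\prec\Psi\tilde\Psi .
\end{equation}
Hence the values at $\hat z$ and at its conjugate contribute $o_*(\rho)$, and we may replace $u$ by $1$. We obtain
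\[
\frac1{\rho ND}\sum_\tau\Delta\mathfrak g_\tau\,\nabla_\tau s(w_j)=-\frac2N\partial_{z_j}\frac{m(z)-m(z_j)}{z-z_j}+o_*(1)=-2\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}+o_*(1).
\]
For a value of $s^-$, the same computation applies with $\tilde z$ near $-2$. There \eqref{eq:trace} is $O(1/N)\ll\rho$, so the contribution is $o_*(1)$. Inserting these estimates in \eqref{eq:loop1} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}

We first prove tightness, using a test function as in \cite{BMP22}. Let $w=x+\ii$ with $0\le x\le\log^{C_2}N$. Put $s=s(w)$ and $\Xi=s^2-w$. From the partial fraction form of $s$,
\[
|s'(w)|\le\im s,\qquad\Big|\partial_{w'}\frac{s(w)-s(w')}{w-w'}\Big|\le\im s\quad\text{at }w'\in\{w,\bar w\}.
\]
Apply Proposition \ref{prop:loop}, with $\varphi=1$, to the monomials of $\Xi\bar\Xi^2$ in $s(w)$ and $s(\bar w)$. Since $s\prec1$, this gives, uniformly in $x$,
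\[
\E|\Xi|^4\le\E\big[\im s\,|\Xi|^3\big]+C\,\E\big[|s|\im s\,|\Xi|^2\big]+o(1).
\]
On the other hand,
\[
\im s\cdot\max\{|s|,\sqrt x\}\le|s-\sqrt x|\,|s+\sqrt x|\le|\Xi|+1 .
\]
Together these give $\E|\Xi|^4\le C$.

Taking $x=0$ shows that $s(\ii)$ is tight. Since $s$ maps the upper half-plane to itself, the function $s$ is tight for locally uniform convergence. Next, a point $x_i\in[x-1,x+1]$ forces $\im s\ge1/2$, and hence $|\Xi|\ge\sqrt x/2-1$. This has probability $O(x^{-2})$. Summing over integers $x$ and recalling the choice of $C_2$, we get
\begin{equation}\label{eq:tail}
\limsup_{n\to\infty}\PP(\ee-\cE\ge t\rho)\le C/t .
\end{equation}

Now take $\varphi$ as in Proposition \ref{prop:loop}, with $1\le\varphi\le2$. Under the probability measure $\varphi\,d\PP/\E\varphi$, the hypothesis of Theorem \ref{thm:BH} holds. So $\sum_i\delta_{x_i}$ converges to the Airy$_1$ process under each of these measures. It is therefore asymptotically independent of $(\mathcal X^+/\sigma,\mathcal X^-/\sigma,s^-)$. The function $s^-$ determines the point process at the lower edge, continuously for the vague topology. The same argument at the lower edge shows that this process converges to Airy$_1$, independently of $\mathcal X^\pm/\sigma$. By \eqref{eq:tail}, vague convergence implies joint convergence of the top points, once the eigenvalues above $4$ are discarded.

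Put $L_n^\pm=q\mathsf L^\pm$. Then \eqref{eq:Lvalue} gives \eqref{eq:L}. Let $x_i^\pm$ be the remaining points at each edge, in decreasing order. Lemma \ref{lem:center} and Proposition \ref{prop:clt} give
\[
\lambda_i^\pm=L_n^\pm+N^{-1/2}\,\mathcal X^\pm/\sigma+q\rho\,x_i^\pm+\varepsilon_n^\pm\big(N^{-1/2}+q\rho\big),
\]
where $\varepsilon_n^\pm\to0$ in probability and does not depend on $i$. Absorb the last term into whichever of the two preceding terms has the larger scale. This proves Theorem \ref{thm:main}, and Corollary \ref{cor:transition} follows at once.

For Corollary \ref{cor:norm}, note that $\|A-\E[A]\|=\max\{\lambda_1^+,\lambda_1^-\}$. Both fluctuation scales tend to zero, while $L_n^--L_n^+\to2(d-1)(1-2p_\infty)$. This settles the case $p_\infty\ne1/2$. If $p=1/2$ and $\omega=0$, the constructions at the two edges have the same parameters, so $L_n^+=L_n^-$. The joint convergence then gives the limit of the maximum. \qed

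\section{Discussion and open questions}

\begin{itemize}
\item Our exponent $C_0$ is large, whereas the norm estimate of \cite{LR22} needs only $np(1-p)/\log n\to\infty$. Does Theorem \ref{thm:main} hold in that whole range?
\item The centering $L_n^\pm$ is defined by the finite procedure of Proposition \ref{prop:P}, and we evaluated it only up to $o(1)$. A closed expression to the precision of the fluctuations would need further terms, whose number grows with $d$ and with the sparsity.
\item We treated Bernoulli weights, which give the adjacency matrix. The matrices of \cite{LR22} allow any bounded law, and also include an unsigned version. We expect a similar theorem for them, with a variance that depends on the fourth moment, but we have not proved it.
\item The $\binom{n-1}{d-1}$ trivial eigenvalues of $A$ form a separate cluster. What are the fluctuations at its edges?
\end{itemize}

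\end{document}
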